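\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sg}{\mathsf{g}}
\DeclareMathOperator*{\Res}{Res}

\begin{document}

\title[Framing duality and quantum mirror curves]{Framing duality for wave functions and a proof of the Sun--Wang--Huang identities for quantum mirror curves}
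\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every smooth semi-projective toric Calabi--Yau threefold with a compact divisor, we prove that certain theta series built from the all-genus Gromov--Witten potential vanish at the quantum periods of the mirror curve. These identities were conjectured by Sun, Wang and Huang. The proof controls the singularities of wave functions by the ordinary vs fully simple duality, in the case where it is a change of framing. As an application, we show that the quantum periods of local $\PP^2$ generate the Betti numbers of the moduli spaces of one-dimensional sheaves on $\PP^2$. This proves the conjecture of Aganagic, Cheng, Dijkgraaf, Krefl and Vafa for this threefold.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The starting point of this paper is a conjecture of Sun, Wang and Huang on quantised mirror curves~\cite{SWH}. We approach it with the ordinary vs fully simple duality of Bychkov, Dunin-Barkowski, Kazarian and Shadrin~\cite{BDKS}.

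The mirror curve of a toric Calabi--Yau threefold can be promoted to a difference operator, and there are two proposals for its spectrum. The first~\cite{NS,WZH} is written in terms of the \emph{quantum periods}, that is, the periods of the all-order WKB solution. The second~\cite{GHM,CGM} is the vanishing of a deformed theta function that contains the Gromov--Witten invariants of all genera. Sun, Wang and Huang traced the agreement of the two proposals to a family of identities: theta series built from the Gromov--Witten potential should vanish at the quantum periods. They conjectured at least $\sg$ inequivalent identities of this kind for any mirror curve of genus $\sg$.

In this literature the quantum periods are used interchangeably with the Nekrasov--Shatashvili limit of the refined BPS invariants. Their equality is a separate conjecture, due to Aganagic, Cheng, Dijkgraaf, Krefl and Vafa~\cite{ACDKV}. For the refined invariants of the threefolds that engineer $SU(N)$ gauge theories, Grassi and Gu~\cite{GG} derived the identities from the blowup formulas of Nakajima and Yoshioka~\cite{NY}. Many other cases were tested in~\cite{SWH,HSW}. For local $\PP^2$, the refined invariants are related to Gromov--Witten theory in~\cite{Bou,BFGW}, and the quantum $A$-period has an enumerative interpretation~\cite{GRZZ}. We know of no earlier proof of the identities for a general toric threefold, nor of the prediction of~\cite{ACDKV} for the quantum $B$-period of local $\PP^2$.

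We prove both statements (Theorem~\ref{th:main} and Corollary~\ref{cor:P2}). The mechanism that we take from~\cite{BDKS} is that the duality changes the distinguished coordinate on the curve, so that poles at the critical points of one coordinate come from holomorphic data on the other side. We show that both the WKB solution and the wave function of topological recursion have holomorphic duals. This forces them to be proportional once their monodromies are matched. The second one is allowed a pole that the first one does not have, and its residue is the theta series.

Several other ingredients are known. The theta-corrected wave function comes from~\cite{EM,BE}, and differential equations for wave functions are derived from loop equations in~\cite{EGMO}. The action of the $x\leftrightarrow y$ swap on wave functions by Gaussian integrals is established in~\cite{ABDKS}. Recent work on theta-corrected wave functions includes~\cite{GZ,HS}. The idea that the zeros of a tau function give quantisation conditions is familiar for Painlev\'e equations~\cite{BGT,BGG}.

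\subsection{Organisation of the paper}
Section~\ref{sec:dual} introduces the duality for wave functions and a criterion for the dual to be holomorphic.

In Section~\ref{sec:mirror} we define mirror curves and their quantum periods, and state the results.

In Section~\ref{sec:TR} we apply the criterion to topological recursion.

Section~\ref{sec:proof} contains the proof of the Sun--Wang--Huang identities. Here we use the remodeling theorem~\cite{EO15,FLZ}.

Section~\ref{sec:dP} treats del Pezzo surfaces, using~\cite{BFGW,OP,Bou,MS}.

\begin{remark}
All our identities are identities of formal series in $\hbar$, and we make no claim about the spectra of operators. For a general threefold we work with the quantum periods themselves; we identify them with refined sheaf invariants only for local $\PP^2$. The converse statement, that the identities determine the quantum periods, is proved only for del Pezzo surfaces.
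\end{remark}

\section{Duality for wave functions}\label{sec:dual}

Let $x,y$ be holomorphic near a point $a$ of a Riemann surface. Assume that $dx$ has a simple zero at $a$ and that $dy(a)\ne0$. Let $\sigma$ be the deck transformation of $x$. We normalise $x(a)=y(a)=0$, which amounts to translating $x$ and multiplying the series below by $e^{-y(a)x/\hbar}$. Then $w\coloneqq x+y$ is a local coordinate. A \emph{WKB series} is an expression
\begin{equation}
\Psi=e^{S_0/\hbar}\sum_{k\ge0}\hbar^kb_k,\qquad dS_0=y\,dx,\qquad b_k\in\CC((w^{1/2})).
\end{equation}
Power series in $x$, $\hat y\coloneqq\hbar\,d/dx$ and $\hbar$ act on WKB series.

In~\cite{BDKS} the two sides of the duality are related by the operator $\cD_\psi$ that multiplies the Schur function $s_\lambda$ by $\prod_{(i,j)\in\lambda}e^{\psi(\hbar(j-i))}$, and by the change of variable $X\mapsto Xe^{\psi(y)}$. We take $\psi(y)=y$ and $X=e^x$, so that the change of variable is the change of framing $x\mapsto w$. On symmetric functions restricted to one variable $X$, the operator $\cD_\psi^{-1}$ is $X^m\mapsto e^{-\hbar m(m-1)/2}X^m$. Up to a shift of $x$ by $\hbar/2$, this is the transform
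\begin{equation}\label{eq:dual}
\Psi^\vee(w)\coloneqq\int\frac{dx}{\sqrt{-2\pi\hbar}}\,e^{(x-w)^2/2\hbar}\,\Psi(x).
\end{equation}
For a WKB series we read~\eqref{eq:dual} as a formal Gaussian integral at the critical point $x+y=w$. It gives $\Psi^\vee=e^{S_0^\vee/\hbar}\sum_k\hbar^kb_k^\vee$, where $dS_0^\vee=y\,dw$ and
\begin{equation}\label{eq:triang}
b_k^\vee=\sqrt{dx/dw}\;\Big(b_k+\sum_{j<k}U_{k-j}b_j\Big).
\end{equation}
Here the $U_i$ are differential operators in $x$ whose coefficients are polynomials in $dx/dw$ and the derivatives $d^ny/dx^n$, $n\geq 1$. In particular, the transform is invertible. Integration by parts and differentiation under the integral give
\begin{equation}\label{eq:intertwine}
(\hat y\Psi)^\vee=\hbar\partial_w\Psi^\vee,\qquad (x\Psi)^\vee=(w-\hbar\partial_w)\Psi^\vee .
\end{equation}

We call a set of WKB series \emph{bounded} if for each $k$ the orders in $w$ of its coefficients $b_k$ are bounded from below. Limits are taken coefficientwise in $\hbar$ and $w$. By~\eqref{eq:triang}, the duality preserves boundedness and is continuous on bounded sets. Hence~\eqref{eq:intertwine} extends to power series in $x$ and $\hat y$.

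\begin{definition}
A WKB series is \emph{regular} at $a$ if $b_k^\vee\in\CC[[w]]$ for all $k$.
\end{definition}

Regular series form a $\CC[[\hbar]]$-module, which is closed under limits within bounded sets. If $\hbar\Psi$ is regular, then so is $\Psi$. The leading half-form $b_0\sqrt{dx}=b_0^\vee\sqrt{dw}$ of a regular series has no pole at $a$.

Regard $s_1\coloneqq y+\sigma^*y$ and $s_2\coloneqq y\cdot\sigma^*y$ as functions of $x$, and put
\begin{equation}
\hat P\coloneqq\hat y^2-\hat y\circ s_1(x)+s_2(x).
\end{equation}

\begin{lemma}\label{lem:criterion}
If $\cM$ is a bounded set of WKB series and $\hat P\cM\subseteq\hbar\cM$, then every element of $\cM$ is regular.
\end{lemma}

\begin{proof}
By~\eqref{eq:intertwine}, on the dual side $\hat P$ has the symbol $y^2-y\,s_1(w-y)+s_2(w-y)$. This symbol vanishes on the curve, and its $y$-derivative at the origin is $-s_2'(0)\ne0$. Therefore $\hbar^{-1}\hat P$ acts on $\sum\hbar^kb_k^\vee$ as $\sum_{j\ge0}\hbar^jT_j$, where the $T_j$ are differential operators over $\CC[[w]]$ and $T_0=c_1(w)\partial_w+c_0(w)$ with $c_1(0)\ne0$.

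Suppose that $\Psi\in\cM$ is not regular. Let $b_k^\vee$ be its first dual coefficient outside $\CC[[w]]$, and let $w^s$ be the lowest term of $b_k^\vee$ with $s\notin\ZZ_{\ge0}$. The $k$-th dual coefficient of $(\hbar^{-1}\hat P)^n\Psi\in\cM$ equals $T_0^nb_k^\vee$ modulo $\CC[[w]]$, so it contains $w^{s-n}$. As $n$ is arbitrary, this contradicts boundedness.
\end{proof}

\section{Mirror curves and quantum periods}\label{sec:mirror}

In this section we fix the conventions on both sides of mirror symmetry and state the results.

\subsection{Geometric set-up}
Let $\cA$ be the set of lattice points of a convex lattice polygon, and let $\cA^\circ$ be the subset of interior points. We assume $\sg\coloneqq|\cA^\circ|\ge1$. A regular triangulation of the polygon into triangles of area $\frac12$ defines a smooth semi-projective toric Calabi--Yau threefold $\cX$. Its toric divisors are $D_v$, $v\in\cA$, and $D_v$ is compact exactly when $v\in\cA^\circ$. For a curve class $\beta$ we write $\beta_v\coloneqq D_v\cdot\beta$.

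The \emph{mirror curve} $\Sigma$ is the smooth compactification of the curve in $(\CC^*)^2$, with coordinates $(e^x,e^y)$, given by
\begin{equation}
H\coloneqq\sum_{v\in\cA}\epsilon_va_ve^{v_1x+v_2y}=0,\qquad
\epsilon_v\coloneqq\begin{cases}-1,&v\in2\ZZ^2,\\ 1,&v\notin2\ZZ^2.\end{cases}
\end{equation}
We work in the large radius region, where $\prod_va_v^{\beta_v}$ is small for all effective $\beta\ne0$. Everything below is analytic in the $a_v$, so we may take $a_v>0$. The mirror map is
\begin{equation}
t_v\coloneqq\log a_v+\mathrm{CT}\,\log\frac{H}{\epsilon_va_ve^{v_1x+v_2y}},\qquad
Q^\beta\coloneqq\prod_{v\in\cA}(\epsilon_ve^{t_v})^{\beta_v},
\end{equation}
where the logarithm is expanded at $1$ and $\mathrm{CT}$ is the constant term in $e^x,e^y$. We use $t=(t_v)_{v\in\cA}$ as coordinates, and write $\partial_v\coloneqq\partial/\partial t_v$ and $[t]\coloneqq\sum_vt_vD_v$.

Let $N_{g,\beta}$ be the Gromov--Witten invariants of $\cX$. Define $F\coloneqq\sum_{g\ge0}\hbar^{2g-2}F_g$ by
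\begin{equation}
(-1)^{g-1}F_g(t)\coloneqq\frac{\delta_{g,0}}6\int_\cX[t]^3-\frac{\delta_{g,1}}{24}\int_\cX c_2(\cX)[t]+\sum_{\beta\ne0}N_{g,\beta}Q^\beta .
\end{equation}
In the two integrals we drop the monomials that involve only non-compact divisors. They would cancel in all our formulas.

\subsection{Cycles}
We recall the tropical description of $\Sigma$, see~\cite{Mik00,Mik04}. The curve has genus $\sg$. It is cut into pairs of pants, one for each triangle, by circles $A_e$, one for each edge $e$ of the triangulation. If $e$ is a boundary edge, then $A_e$ surrounds a puncture, which we denote by $c_e$. The form
\[
\tau\coloneqq dx/H_y=-dy/H_x
\]
has no zeros or poles outside the punctures. For an oriented edge $e=[v,v']$, the monomials $v$ and $v'$ dominate near $A_e$. There we have an annular coordinate $\zeta$ in which $e^{u_1x+u_2y}$ is close to a multiple of $\zeta^{\det(v'-v,u)}$. We orient $A_e$ counterclockwise in $\zeta$. Then
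\begin{equation}\label{eq:winding}
\tau/d\zeta\quad\text{has winding number }\det(v,v')-1\text{ along }A_e .
\end{equation}
For a counterclockwise boundary edge, this number is the order of $\tau$ at $c_e$.

Let $R_v\subset\mathbb R^2$ be the region where $t_v+v_1x+v_2y$ is maximal. Our signs $\epsilon_v$ are the Harnack signs. They have the property that in one real quadrant the monomials congruent to $v$ modulo $2$ have one sign and all the others have the opposite sign. No neighbour of $v$ is congruent to $v$. So in this quadrant $\Sigma$ has a real branch $\gamma_v$ whose logarithmic image follows $\partial R_v$. We orient it with $R_v$ on its left. It is an oval for $v\in\cA^\circ$, and an arc between two punctures otherwise.

Normalise intersection numbers so that a small positive circle around the end point of a path meets the path with index $1$. For $e=[v,v']$ we then have
\begin{equation}\label{eq:intersections}
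\langle A_e,\gamma_u\rangle=\delta_{u,v'}-\delta_{u,v},
\end{equation}
while an oval has intersection number zero with every $\gamma_u$. For a vector $m=(m_v)$ we write $\gamma_m\coloneqq\sum m_v\gamma_v$ and $\partial_m\coloneqq\sum m_v\partial_v$. Vectors indexed by $\cA^\circ$ are extended by zero.

We choose the lattice coordinates to correspond to a generic framing, as in~\cite{FLZ}. In particular, no edge is horizontal. Then $dx$ has a simple pole at every puncture and one simple zero in every pair of pants. Let $\cR$ be the set of these zeros. Whenever necessary, contours are slightly deformed to avoid $\cR$.

\subsection{Quantum periods}
The \emph{quantum mirror curve} is the Weyl quantisation
\[
\hat H\coloneqq\sum_{v\in\cA}\epsilon_va_ve^{v_1x+v_2\hat y}.
\]
Consider a solution $\Psi_H=\exp\sum_{k\ge0}\hbar^{k-1}S_k$ of $\hat H\Psi_H=0$ with $dS_0=y\,dx$. Explicitly, the equation is
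\begin{equation}\label{eq:WKB}
\sum_v\epsilon_va_ve^{v_1x}\exp\Big(\frac{\hbar v_1v_2}2+\sum_{k\ge0}\hbar^{k-1}\big(S_k(x+\hbar v_2)-S_k(x)\big)\Big)=0 .
\end{equation}
It determines the forms $dS_k$ one after another. At first order it gives $S_1=-\frac12\log H_y$, so that
\begin{equation}
\Psi_H\sqrt{dx}=e^{S_0/\hbar}\sqrt\tau\;e^{\Xi},\qquad \Xi\coloneqq\sum_{k\ge2}\hbar^{k-1}S_k .
\end{equation}

\begin{lemma}\label{lem:WKB}
For $k\ge2$ the form $dS_k$ is meromorphic on $\Sigma$, has poles only at $\cR$, and has no residues. The series $\Psi_H$ is regular at every point of $\cR$.
\end{lemma}

\begin{proof}
Let a prime denote $d/dx$. The coefficient of $\hbar^k$ in~\eqref{eq:WKB} expresses $H_yS_k'$ as a linear combination of the monomials of $H$. Its coefficients are polynomials in $y',S_1',\dots,S_{k-1}'$ and their derivatives. Hence $dS_k$ is meromorphic, with poles at most at $\cR$ and at the punctures.

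Consider a puncture, and divide~\eqref{eq:WKB} by a monomial $M$ from the corresponding side of the polygon. All monomials become holomorphic at the puncture, and those outside this side vanish there. The function $H_y/M$ does not vanish there, since the polynomial of the side has simple roots and the side is not horizontal. The vector field $d/dx$ has a zero at the puncture. By induction, $y'$ and all $S_k'$, $k\ge1$, are holomorphic there, and their derivatives vanish. Let $\kappa$ and $s$ be the values of $y'$ and $\sum_{k\ge1}\hbar^kS_k'$ at the puncture. The number $h=v_1+\kappa v_2$ is the same for all $v$ on the side. So at the puncture~\eqref{eq:WKB} becomes
\[
\sum_{v\in\text{side}}\frac{\epsilon_va_ve^{v_1x+v_2y}}{M}\,e^{v_2(s+\hbar h/2)}=0 .
\]
The root is simple, so $s=-\hbar h/2$. Thus for $k\ge2$ the function $S_k'$ vanishes at the puncture, and $dS_k$ is holomorphic there.

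Now let $a\in\cR$. By~\eqref{eq:intertwine}, the dual of $\hat H$ is the Weyl quantisation of $H(w-y,y)$. The $y$-derivative of this function at $a$ is $-H_x\ne0$. The same recursion therefore gives a solution of the dual equation with holomorphic coefficients. Its inverse transform is regular and is annihilated by $\hat H$, so it equals $\Psi_H$ up to a constant factor. By~\eqref{eq:triang}, its coefficients divided by the leading one are Laurent series in $w$. Hence $S_k$ has no logarithmic term for $k\ge2$.
\end{proof}

By the lemma, the periods of $d\Xi$ over the $A_e$ form a cocycle on the triangulation that vanishes on the boundary. So there are unique $\mu_v,\nu_v\in\hbar\,\CC[[\hbar]]$, $v\in\cA^\circ$, such that
\begin{equation}\label{eq:munu}
\oint_{A_{[v,v']}}d\Xi=2\pi i\,(\mu_{v'}-\mu_v),\qquad \oint_{\gamma_v}d\Xi=\nu_v .
\end{equation}

\begin{definition}
The \emph{quantum $A$- and $B$-periods} are
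\begin{equation}
\hat t\coloneqq t+\hbar\mu,\qquad \Pi_v\coloneqq\partial_vF_0(t)+\hbar\nu_v,\quad v\in\cA^\circ .
\end{equation}
\end{definition}

Here $\partial_vF_0$ is the classical period $\oint_{\gamma_v}y\,dx$ up to an additive constant, see~\eqref{eq:second} below.

\begin{remark}
The quantum periods do not depend on the choice of lattice coordinates. Indeed, $SL_2(\ZZ)$ is generated by $y\mapsto y+x$, which multiplies $\Psi_H$ by $e^{x^2/2\hbar}$, and by $x\mapsto x+y$, which acts by~\eqref{eq:dual}. By~\eqref{eq:triang}, the latter changes each $S_k$, $k\ge2$, by a single-valued function.
\end{remark}

\subsection{The Sun--Wang--Huang identities}
Let $\rho\in(\frac12\ZZ)^{\cA}$ be such that $2\rho_v$ is odd exactly when $v\in2\ZZ^2$. For every edge $e=[v,v']$ we then have
\begin{equation}\label{eq:me}
m_e\coloneqq\tfrac12\big(\det(v,v')-1\big)-\rho_{v'}+\rho_v\in\ZZ,
\end{equation}
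because $\det(v,v')$ is even exactly when one of $v,v'$ lies in $2\ZZ^2$. We call $\rho$ \emph{admissible} if $m_e\ge0$ for all counterclockwise boundary edges. By Pick's formula, the sum $\Delta_\rho\coloneqq\sum m_ec_e$ over these edges is a divisor of degree $\sg-1$. Every effective divisor of this degree supported on the punctures arises from an admissible $\rho$.

\begin{theorem}[Conjectured by Sun, Wang and Huang~\cite{SWH}]\label{th:main}
For every admissible $\rho$,
\begin{equation}\label{eq:main}
\sum_{n\in\ZZ^{\cA^\circ}}(-1)^{\sum_vn_v}\exp\Big(F\big(\hat t+\hbar(\rho+n)\big)-F\big(\hat t+\hbar\rho\big)-\frac1\hbar\sum_{v\in\cA^\circ}n_v\Pi_v\Big)=0 .
\end{equation}
Each summand is a power series in $\hbar$, and the sum converges absolutely in every order.
\end{theorem}

The proof is given in Section~\ref{sec:proof}. The class $2\sum_v\rho_vD_v$ plays the role of the vector $\mathbf r$ of~\cite{SWH}, and the signs $\epsilon_v$ play the role of the $B$-field.

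\begin{remark}
Adding to $\rho$ an element of $\ZZ^{\cA^\circ}$ or an integral affine function of $v$ gives an equivalent identity, and changes $\Delta_\rho$ by the divisor of a monomial. There are at least $\sg$ classes of admissible $\rho$, as predicted in~\cite{SWH}. To see this, consider the group of degree zero divisors on the punctures modulo the divisors of monomials. With four or more punctures it is infinite. With three punctures it has order $2\sg+1$ and is generated by the difference of any two of them. So some difference $c-c'$ has order greater than $\sg$, and the divisors $jc+(\sg-1-j)c'$, $0\le j<\sg$, are inequivalent.
\end{remark}

\subsection{Del Pezzo surfaces}\label{sec:dPstatement}
Let $V$ be a toric del Pezzo surface and let $\cX$ be its canonical bundle. Then $\cA^\circ=\{0\}$, and $\rho_v=\frac12\delta_{v,0}$ is admissible. Let $E\subset V$ be a smooth anticanonical curve. Denote by $N^{V/E}_{g,\beta}$ the integral of $(-1)^g\lambda_g$ over the virtual class of genus $g$ relative stable maps of class $\beta$ that meet $E$ at a single point. Write $\hat Q^\beta$ for $Q^\beta$ evaluated at $\hat t$.

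\begin{theorem}\label{th:dP}
We have
\begin{equation}
\Pi_0=-\frac12\int_V[\hat t\,]^2-\frac{\chi(V)}{24}\hbar^2+\sum_{g\ge0}\sum_{\beta\ne0}(-1)^{\beta\cdot E+g-1}N^{V/E}_{g,\beta}\,\hbar^{2g}\hat Q^\beta .
\end{equation}
\end{theorem}

Let $M_d$ be the moduli space of stable one-dimensional sheaves on $\PP^2$ of degree $d$ and Euler characteristic $1$. Put $q=e^\hbar$ and
\[
\Omega_d(q)\coloneqq(-1)^{d^2+1}q^{-(d^2+1)/2}\sum_jb_{2j}(M_d)\,q^j .
\]

\begin{corollary}[Conjectured in~\cite{ACDKV}]\label{cor:P2}
The quantum periods of $e^{x}+e^{\hat y}+e^{-x-\hat y}-a_0$ satisfy
\begin{equation}
\Pi_0=-\frac92\hat t_0^{\,2}-\frac{\hbar^2}8+\hbar\sum_{d,k\ge1}\frac{3d}k\,\frac{\Omega_d(q^k)}{q^{k/2}-q^{-k/2}}\big(-e^{-3\hat t_0}\big)^{kd}.
\end{equation}
\end{corollary}

Both statements are proved in Section~\ref{sec:dP}.

\begin{example}
Put $s=q^{1/2}-q^{-1/2}$ and $[m]_q=(q^{m/2}-q^{-m/2})/s$. The Gopakumar--Vafa invariants of local $\PP^2$ in degrees $1,2,3$ are $3,-6,27$ in genus zero and $0,0,-10$ in genus one. The terms $n=0,-1$ of~\eqref{eq:main} give $\Omega_1=[3]_q$ and $\Omega_2=-[6]_q$. In degree three the terms $n=1,-2$ also contribute, and we find
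\[
9\,\Omega_3=(27+10s^2)[9]_q-s^2[9]_q=9\,[3]_q[9]_q .
\]
This agrees with the fact that $M_1=\PP^2$, $M_2=\PP^5$, and $M_3$ is a $\PP^8$-bundle over $\PP^2$.
\end{example}

\section{Wave functions of topological recursion}\label{sec:TR}

In this section we attach a wave function to a chain on $\Sigma$ and prove that it is regular.

\subsection{Topological recursion}
Let $B$ be the fundamental bidifferential of $\Sigma$ with vanishing $A_e$-periods. Let $\omega_{g,n}$ be the differentials of topological recursion~\cite{EO07} with $\omega_{0,1}=y\,dx$ and $\omega_{0,2}=B$. We need the following properties~\cite{EO07,BS}. For $2g-2+n>0$ the $\omega_{g,n}$ are symmetric, have poles only at $\cR$, have no residues, and have vanishing $A_e$-periods. For all $g$, $n$ and $a\in\cR$, the expressions
\begin{gather}
\frac{\omega_{g,n+1}(z,I)+\omega_{g,n+1}(\sigma z,I)}{dx(z)},\label{eq:loop1}\\
\frac1{dx(z)^2}\Big(\omega_{g-1,n+2}(z,\sigma z,I)+\sum_{\substack{g_1+g_2=g\\ I_1\sqcup I_2=I}}\omega_{g_1,|I_1|+1}(z,I_1)\,\omega_{g_2,|I_2|+1}(\sigma z,I_2)\Big)\label{eq:loop2}
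\end{gather}
are holomorphic at $z=a$. These are the linear and quadratic loop equations.

\subsection{The wave function of a chain}
Let $\Gamma$ be a one-chain in $\Sigma\setminus\cR$. We allow complex coefficients, and coefficients in $\CC[[\hbar]]$ for closed curves. Put
\begin{equation}
\eta_\Gamma(z)\coloneqq\int_\Gamma B(z,\cdot),\qquad
Z(\Gamma)\coloneqq\exp\sum_{\substack{2g-2+n>0\\ n\ge1}}\frac{\hbar^{2g-2+n}}{n!}\int_\Gamma\!\cdots\!\int_\Gamma\omega_{g,n}.
\end{equation}
The form $\eta_\Gamma$ is meromorphic on $\Sigma$, with simple poles whose residues are given by $\partial\Gamma$. For a closed curve $C$ we have the reciprocity law
\begin{equation}\label{eq:reciprocity}
\oint_C\eta_\Gamma=\int_\Gamma\eta_C+2\pi i\,\langle C,\Gamma\rangle .
\end{equation}
Note that $\eta_{A_e}=0$. We abbreviate $\eta_v\coloneqq\eta_{\gamma_v}$ and $\eta_m\coloneqq\eta_{\gamma_m}$.

Now let $\Gamma_p$ be a family of chains obtained by moving one end point $p$, with $\partial\Gamma_p=p+\sum_c\alpha_c\,c$. Its \emph{wave function} is
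\begin{equation}\label{eq:wave}
\Psi_\Gamma(p)\coloneqq e^{S_0/\hbar}K(p)Z(\Gamma_p),\qquad
d\log K(p)\coloneqq\lim_{z\to p}\Big(\eta_{\Gamma_p}(z)-\frac{dx(z)}{x(z)-x(p)}\Big).
\end{equation}
Take a disc or an annulus in $\Sigma$ with a coordinate $\zeta$ and a point $p_0$. Write $B=\frac{d\zeta\,d\zeta'}{(\zeta-\zeta')^2}+B_\zeta$ there. Splitting $\Gamma_p=\Gamma_{p_0}+[p_0,p]$ in~\eqref{eq:wave}, we get
\begin{equation}\label{eq:K}
K(p)\sqrt{dx/d\zeta}=\frac{\mathrm{const}}{\zeta(p)-\zeta(p_0)}\exp\Big(\int^p\eta_{\Gamma_{p_0}}+\frac12\int_{p_0}^p\int_{p_0}^pB_\zeta\Big).
\end{equation}
Thus the half-form $K\sqrt{dx}$ has order $\alpha_c$ at $c$, and has no other zeros or poles. When $p$ goes once around the core $C$ of an annulus, \eqref{eq:reciprocity} shows that~\eqref{eq:K} is multiplied by
\begin{equation}\label{eq:Kmonodromy}
\exp\Big(2\pi i\,\langle C,\Gamma_{p_0}\rangle+\int_{\Gamma_p}\eta_C+\frac12\oint_C\eta_C\Big).
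\end{equation}

\subsection{Regularity from the loop equations}

\begin{proposition}\label{prop:regular}
The wave function $\Psi_\Gamma$ is regular at every $a\in\cR$.
\end{proposition}

\begin{proof}
We normalise $x(a)=y(a)=0$; this preserves the loop equations. Fix a small $\sigma$-invariant disc around $a$ that contains none of the points $c$. For a finite set $I$ of points of the punctured disc, define
\[
W_I(p)\coloneqq\sum_{g,n\ge0}\frac{\hbar^{2g-2+|I|+n}}{n!}\,
\frac{\int_{\Gamma_p}\cdots\int_{\Gamma_p}\omega_{g,|I|+n}(I,\cdot)}{\prod_{z\in I}dx(z)},\qquad
\Psi_I\coloneqq\Psi_\Gamma\sum_{\{I_1,\dots,I_l\}}\prod_{j=1}^lW_{I_j}.
\]
The term $\omega_{0,1}$ is omitted from the first sum, and the second sum runs over the set partitions of $I$. Each $\Psi_I$ is a WKB series in $p$ at $a$, and $\Psi_\emptyset=\Psi_\Gamma$.

The family $\{\Psi_I\}$ is bounded. Indeed, the factors that come from $B$ are holomorphic at $p=a$. A term of order $\hbar^k$ contains at most $k$ other differentials $\omega_{g,n}$, each with $2g-2+n\le k$. Let $\cM$ be the closure of the linear span of all $\hbar^ix^j\hat y^l\Psi_I$. It is bounded too, since $\hat y$ lowers the order in $w$ by at most two for each power of $\hbar$. The commutators $[\hat P,x^j\hat y^l]$ map $\cM$ to $\hbar\cM$. By Lemma~\ref{lem:criterion}, it is therefore enough to show that $\hat P\Psi_I\in\hbar\cM$ for all $I$.

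Differentiating in $p$ replaces one integration over $\Gamma_p$ by evaluation at $p$. Together with the definition of $K$, this gives, as $z\to p$,
\begin{equation}\label{eq:OPE}
y(z)\Psi_I+\hbar\Psi_{I\cup z}=\frac{\hbar\Psi_I}{x(z)-x(p)}+\hat y\Psi_I+O\big(x(z)-x(p)\big).
\end{equation}
Write $\bar z=\sigma z$, and consider the following functions of $\xi=x(z)$:
\begin{align*}
L_1(\xi)&\coloneqq s_1(\xi)\Psi_I+\hbar\big(\Psi_{I\cup z}+\Psi_{I\cup\bar z}\big),\\
L_2(\xi)&\coloneqq s_2(\xi)\Psi_I+\hbar\big(y(\bar z)\Psi_{I\cup z}+y(z)\Psi_{I\cup\bar z}\big)+\hbar^2\Psi_{I\cup\{z,\bar z\}}.
\end{align*}
The blocks that contain $z$ or $\bar z$ combine into integrals of~\eqref{eq:loop1} and~\eqref{eq:loop2} over $\Gamma_p$. Hence $L_1$ and $L_2$ are holomorphic at $\xi=0$. Choose $r>0$ smaller than all $|x(z')|$, $z'\in I$, and let $0<|x(p)|<r$. Then the only pole of $L_1$ and $L_2$ in the disc $|\xi|\le r$ is at $\xi=x(p)$.

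For $z$ near $p$ put $f(\xi,p)\coloneqq y(\bar z)\Psi_I+\hbar\Psi_{I\cup\bar z}$. This is holomorphic at $\xi=x(p)$. Formula~\eqref{eq:OPE}, applied to $I$ and to $I\cup\bar z$, gives
\[
L_1=\frac{\hbar\Psi_I}{\xi-x(p)}+\hat y\Psi_I+f(\xi,p)+\cdots,\qquad
L_2=\frac{\hbar f(\xi,p)}{\xi-x(p)}+\hbar\frac{\partial f(\xi,p)}{\partial x(p)}+\cdots,
\]
where the dots vanish at $\xi=x(p)$. Put $f_0(p)\coloneqq f(x(p),p)$ and
\[
C_k\coloneqq\frac1{2\pi i}\oint_{|\xi|=r}\frac{L_k(\xi)\,d\xi}{\xi-x(p)},\qquad k=1,2 .
\]
The residue theorem gives $C_1=\hat y\Psi_I+f_0$ and $C_2=\hat yf_0$. Therefore
\[
\hat y^2\Psi_I-\hat yC_1+C_2=0 .
\]
On the other hand, expand the Cauchy kernel in powers of $x(p)$ and approximate the integral by Riemann sums. The definition of $L_k$ then gives $C_k\in s_k(x)\Psi_I+\hbar\cM$. Thus $\hat P\Psi_I\in\hbar\cM$.
\end{proof}

\section{Proof of the Sun--Wang--Huang identities}\label{sec:proof}

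We first prove a vanishing statement on the curve, and then express it in terms of Gromov--Witten invariants.

\subsection{Vanishing of the theta series}
For a chain $\Gamma$ define
\begin{equation}
\Theta(\Gamma)\coloneqq\sum_{n\in\ZZ^{\cA^\circ}}(-1)^{\sum n_v}\exp\Big(-\sum_vn_v\nu_v+\int_\Gamma\eta_n+\frac12\oint_{\gamma_n}\eta_n\Big)Z(\Gamma+\gamma_n).
\end{equation}
By~\eqref{eq:intersections}, the ovals and suitable sums of the $A_e$ form a symplectic basis of $H_1(\Sigma,\ZZ)$. By Riemann's bilinear relations, the quadratic form $\oint_{\gamma_n}\eta_n$ has negative definite real part. So the sum converges absolutely and locally uniformly in each order in $\hbar$. Since $\oint_{A_e}\eta_n\in2\pi i\ZZ$, and by a shift of $n$, we have
\begin{equation}\label{eq:Thetamonodromy}
\Theta(\Gamma+A_e)=\Theta(\Gamma),\qquad
\Theta(\Gamma+\gamma_v)=-\exp\Big(\nu_v-\int_\Gamma\eta_v-\frac12\oint_{\gamma_v}\eta_v\Big)\Theta(\Gamma),\quad v\in\cA^\circ .
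\end{equation}

\begin{proposition}\label{prop:vanishing}
If $\rho$ is admissible, then $\Theta(\gamma_{\rho+\mu})=0$.
\end{proposition}

\begin{proof}
Write $\Delta_\rho=d_2+\dots+d_\sg$, where the $d_j$ are punctures. Choose generic points $o_1,\dots,o_\sg\in\Sigma$. Then any meromorphic function whose poles are bounded by $O\coloneqq o_1+\dots+o_\sg$ is constant. Consider the chains
\[
\Gamma_p\coloneqq\gamma_{\rho+\mu}+[o_1,p]+\sum_{j=2}^{\sg}[o_j,d_j],
\]
where $[\cdot,\cdot]$ denotes a path. By~\eqref{eq:winding}, \eqref{eq:intersections} and~\eqref{eq:me},
\begin{equation}\label{eq:boundary}
\partial\Gamma_p=p-O+\tfrac12\operatorname{div}\tau .
\end{equation}
Put $\Psi(p)\coloneqq e^{S_0/\hbar}K(p)\Theta(\Gamma_p)$. The $n$-th term of this sum is a constant multiple of the wave function of $\Gamma_p+\gamma_n$, and the partial sums form a bounded set. By Proposition~\ref{prop:regular}, $\Psi$ is regular at every point of $\cR$.

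Consider the ratio
\[
\frac{\Psi}{\Psi_H}=\frac{K\sqrt{dx}\;\Theta(\Gamma_p)}{\sqrt\tau\,e^\Xi}=\sum_{k\ge0}\hbar^kf_k(p).
\]
By~\eqref{eq:boundary} and Lemma~\ref{lem:WKB}, each $f_k$ is locally meromorphic on $\Sigma$. It is holomorphic outside $\cR$ and $O$, in particular at the punctures, and has at most simple poles at $O$.

We check that the $f_k$ are single-valued. For each of the following loops, we divide the numerator and the denominator by $\sqrt{d\zeta}$, where $\zeta$ is an annular coordinate.
\begin{itemize}
\item Along $A_{[v,v']}$, the numerator is multiplied by $\exp2\pi i(\rho_{v'}-\rho_v+\mu_{v'}-\mu_v)$, by~\eqref{eq:Kmonodromy} and~\eqref{eq:Thetamonodromy}. The denominator is multiplied by $(-1)^{\det(v,v')-1}\exp2\pi i(\mu_{v'}-\mu_v)$, by~\eqref{eq:winding} and~\eqref{eq:munu}. These factors agree by~\eqref{eq:me}.
\item Along an oval $\gamma_v$, the intersection number in~\eqref{eq:Kmonodromy} is an integer. So by~\eqref{eq:Thetamonodromy} the numerator is multiplied by $-e^{\nu_v}$. The form $\tau$ is real and non-zero on the tangent vectors of the oval, so $\tau/d\zeta$ has winding number $\pm1$. Hence the denominator is multiplied by $-e^{\nu_v}$ as well.
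\end{itemize}
This holds for every branch of the ratio. The quotient of $\pi_1(\Sigma)$ by the loops $A_e$ is the fundamental group of the planar graph dual to the triangulation, and the ovals go around its bounded faces. So these loops generate $\pi_1(\Sigma)$ as a normal subgroup, and the $f_k$ are meromorphic functions on $\Sigma$.

Suppose that $f_0,\dots,f_{k-1}$ are constant, for some $k\ge0$. Then $\hbar^{-k}\big(\Psi-\sum_{j<k}\hbar^jf_j\Psi_H\big)$ is regular at $\cR$. Its leading half-form is $f_k\sqrt\tau$, so $f_k$ has no poles at $\cR$. By the choice of $O$, it is constant. Hence all the $f_k$ are constant.

Since $K$ has a simple pole at $o_1$, it follows that $\Theta(\Gamma_p)$ vanishes at $p=o_1$:
\[
\Theta\Big(\gamma_{\rho+\mu}+\sum_{j=2}^\sg[o_j,d_j]\Big)=0 .
\]
The forms integrated in $\Theta$ are holomorphic at the punctures. We may therefore let $o_j$ tend to $d_j$ and shrink the paths.
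\end{proof}

\subsection{Passing to Gromov--Witten invariants}
At fixed $x$ we have
\begin{equation}\label{eq:variation}
\partial_u(y\,dx)=\eta_u,\qquad u\in\cA .
\end{equation}
Indeed, the left side equals $-(\partial_uH)\tau$, so both sides have at most simple poles, located at the punctures. The derivative $\partial_ut_v$ is the average of $\partial_uH/H$ over a torus lying above $R_v$. For an edge $e=[v,v']$, the tori above $R_v$ and $R_{v'}$ differ by the tube around $A_e$. Taking the residue gives $\oint_{A_e}\partial_u(y\,dx)=2\pi i(\delta_{u,v'}-\delta_{u,v})$. By~\eqref{eq:intersections} and~\eqref{eq:reciprocity}, $\eta_u$ has the same periods. Since the boundary edges account for the residues, the two forms coincide.

Given~\eqref{eq:variation}, the variational formula~\cite[Section 5]{EO07} states that $\partial_u\omega_{g,n}=\int_{\gamma_u}\omega_{g,n+1}$. For the free energies $F_g^{\mathrm{TR}}$ of topological recursion it reads
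\begin{equation}\label{eq:FTR}
\partial_{v_1}\cdots\partial_{v_n}F_g^{\mathrm{TR}}=\int_{\gamma_{v_1}}\!\cdots\int_{\gamma_{v_n}}\omega_{g,n},\qquad 2g-2+n>0,
\end{equation}
where $v_1,\dots,v_n\in\cA$. For $g=0,1$ this can be taken as the definition of $F_g^{\mathrm{TR}}$. We use the closed sector of the remodeling theorem in the following form.

\begin{theorem}[\cite{EO15,FLZ}]\label{th:remodeling}
In the large radius region the series $F_g$ converge. For a generic framing, $F_g^{\mathrm{TR}}-F_g$ is a polynomial in $t$ of degree at most $3$ for $g=0$, at most $1$ for $g=1$, and $0$ for $g\ge2$.
\end{theorem}

In~\cite{FLZ} three of the coefficients of $H$ are normalised to $1$. This makes no difference here: restoring them rescales $H$ and translates $x,y$, which changes neither the $Q^\beta$ nor the integrals in~\eqref{eq:FTR}. The polynomial terms depend on equivariant conventions, so we determine the ones we need directly.

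\begin{proposition}\label{prop:dictionary}
For $v\in\cA^\circ$ and $u,v_2,\dots,v_n\in\cA$ we have
\begin{align}
\partial_u\partial_vF_0&=\oint_{\gamma_v}\eta_u=\int_{\gamma_u}\eta_v,\label{eq:second}\\
\partial_v\partial_{v_2}\cdots\partial_{v_n}F_g&=\oint_{\gamma_v}\int_{\gamma_{v_2}}\!\cdots\int_{\gamma_{v_n}}\omega_{g,n},\qquad 2g-2+n>0.\label{eq:higher}
\end{align}
\end{proposition}

\begin{proof}
By Theorem~\ref{th:remodeling}, formula~\eqref{eq:higher} holds except possibly for additive constants when $(g,n)$ is $(0,3)$ or $(1,1)$. The two integrals in~\eqref{eq:second} agree by~\eqref{eq:reciprocity}, and they differ from $\partial_u\partial_vF_0$ by an affine function of $t$. We let $t$ tend to infinity along a ray in the large radius region.

By~\eqref{eq:variation}, $-\oint_{\gamma_v}\eta_u$ is the $t_u$-derivative of the area enclosed by the logarithmic image of $\gamma_v$. Near each corner of $R_v$, in suitable unimodular affine coordinates, this image is an exponentially small perturbation of $e^x+e^y=1$. Hence the enclosed area differs from the area of $R_v$ by a constant, up to a term that is exponentially small together with its derivatives. The polygon $R_v$ is the moment polygon of $D_v$ for the K\"ahler class $-[t]$, so its area is $\frac12\int_{D_v}[t]^2$. The affine function therefore tends to zero along an open set of rays, and so it vanishes. This proves~\eqref{eq:second}, and differentiating it gives the case $(0,3)$.

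In the same limit $\Sigma$ degenerates to a union of three-punctured spheres, and $B$ tends to the standard bidifferential on each of them~\cite[Chapter III]{Fay}. The necks do not contribute to $\oint_{\gamma_v}\omega_{1,1}$, since $\oint_{A_e}\omega_{1,1}=0$. So the limit of this integral is a sum over the triangles at $v$.

Consider the sphere of one such triangle. Let $a$ be the zero of $dx$ on it, and let $k_1,k_2,k_3$ be the residues of $dx$ at the punctures, with $k_1$ corresponding to the edge opposite to $v$. On this sphere $\eta_v=k_1dy+\mathrm{const}\cdot dx$. By the residue theorem and~\eqref{eq:loop1}, the contribution of the triangle is $k_1\Res_ay\,\omega_{1,1}$. Let $B_x$ be the restriction of $B-\frac{dx\,dx'}{(x-x')^2}$ to the diagonal. The loop equations give $\Res_a(2y\,\omega_{1,1}+B_x/dx)=0$. The residue of $B_x/dx$ at the $i$-th puncture is $-1/(12k_i)$. So the contribution equals
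\[
-\frac{k_1}{24}\Big(\frac1{k_1}+\frac1{k_2}+\frac1{k_3}\Big).
\]
The $k_i$ are the tangent weights of the framing torus at the corresponding fixed point of $\cX$, and $k_1$ is the weight normal to $D_v$. By the localisation formula, the sum over the triangles is $-\frac1{24}\int_{D_v}c_2(\cX)$. This is the limit of $\partial_vF_1$, which settles the case $(1,1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Put $m=\rho+\mu$, so that $\hat t+\hbar\rho=t+\hbar m$. Expand $F(t+\hbar m+\hbar n)-F(t+\hbar m)$ in a Taylor series at $t$. Every term contains a derivative $\partial_n$, so Proposition~\ref{prop:dictionary} applies and gives
\[
F(t+\hbar m+\hbar n)-F(t+\hbar m)=\frac1\hbar\partial_nF_0(t)+\int_{\gamma_m}\eta_n+\frac12\oint_{\gamma_n}\eta_n+\log\frac{Z(\gamma_m+\gamma_n)}{Z(\gamma_m)} .
\]
Since $\Pi_v=\partial_vF_0(t)+\hbar\nu_v$, the left side of~\eqref{eq:main} equals $\Theta(\gamma_m)/Z(\gamma_m)$. It vanishes by Proposition~\ref{prop:vanishing}.
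\end{proof}

\section{Proof of the formulas for del Pezzo surfaces}\label{sec:dP}

We use the notation of Section~\ref{sec:dPstatement}, and write $t+k\hbar$ for the shift of $t_0$ alone. Note that $\partial_0Q^\beta=-(\beta\cdot E)Q^\beta$. Put $\tilde Q\coloneqq\exp\partial_0^2F_0=\pm Q^E(1+O(Q))$. Re-expand $\Pi_0$ as a function of $\hat t=t+O(\hbar^2)$, and rename its argument $t$. Theorem~\ref{th:main} then says that $W=\Pi_0/\hbar$ solves
\begin{equation}\label{eq:genusone}
\sum_{n\in\ZZ}(-1)^n\exp\Big(F\big(t+(n+\tfrac12)\hbar\big)-F\big(t+\tfrac12\hbar\big)-nW(t)\Big)=0,\qquad W=\frac{\partial_0F_0}\hbar+\sum_{k\ge1}\hbar^kW_k .
\end{equation}
The coefficient of $\hbar^k$ in this equation involves only $W_1,\dots,W_k$. It contains $W_k$ linearly, with the factor
\[
-\sum_{n\in\ZZ}(-1)^nn\,\tilde Q^{n(n+1)/2}=-1+O(Q).
\]
So the solution is unique, whether the $W_k$ are taken to be functions or formal series in $Q$, and it is given by convergent series. It remains to show that the relative invariants give a solution.

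\begin{proof}[Proof of Theorem~\ref{th:dP}]
Define
\[
G_g\coloneqq\frac{\delta_{g,0}}6\int_\cX[t]^3+\delta_{g,1}\frac{\chi(V)}{24}t_0+\sum_{\beta\ne0}\frac{(-1)^{\beta\cdot E+g-1}}{\beta\cdot E}N^{V/E}_{g,\beta}Q^\beta,\qquad
W\coloneqq-\sum_{g\ge0}\hbar^{2g-1}\partial_0G_g .
\]
We have to prove that this $W$ satisfies~\eqref{eq:genusone}.

In our notation, the local/relative correspondence of Bousseau, Fan, Guo and Wu~\cite{BFGW} states that, up to terms independent of $t_0$,
\begin{equation}\label{eq:BFGW}
F_g=-G_g+\sum_{l\ge0}\frac1{l!}\sum_{\substack{h+g_1+\dots+g_l=g\\ k_1+\dots+k_l=2h-2\\ (k_j,g_j)\ne(0,0)}}F^E_{h;k_1,\dots,k_l}\prod_{j=1}^l\big(-\partial_0^{k_j+2}G_{g_j}\big).
\end{equation}
All indices are non-negative, and
\[
F^E_{h;k_1,\dots,k_l}\coloneqq-\frac{\delta_{l,0}}{24}\log\tilde Q+\sum_{d\ge0}\tilde Q^d\big\langle\tau_{k_1}(\mathrm{pt})\cdots\tau_{k_l}(\mathrm{pt})\big\rangle^E_{h,d}
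\]
is the series of connected stationary invariants of $E$. In particular, $\partial_0G_0=-\partial_0F_0$, so $W$ has the required leading term.

By Okounkov and Pandharipande~\cite{OP}, the disconnected stationary invariants of $E$ in degree $d$ are $\sum_{|\lambda|=d}\prod_j\mathbf p_{k_j+1}(\lambda)/(k_j+1)!$, where
\[
\sum_{k\ge1}\mathbf p_k(\lambda)\frac{z^k}{k!}=\sum_{i\ge1}\Big(e^{(\lambda_i-i+\frac12)z}-e^{(-i+\frac12)z}\Big)+\frac1{2\sinh(z/2)}-\frac1z .
\]
We have $\mathbf p_1(\lambda)=|\lambda|-\frac1{24}$, so the powers of $\tilde Q$ supply exactly the insertions $(k_j,g_j)=(0,0)$ omitted from~\eqref{eq:BFGW}. Summing~\eqref{eq:BFGW} with the weights $\hbar^{2g-2}$, we obtain
\[
F=-\sum_g\hbar^{2g-2}G_g+\log\sum_\lambda\exp\Big(\sum_{k\ge1}\frac{\mathbf p_k(\lambda)}{k!}(\hbar\partial_0)^kW\Big)=\Phi+\log T,
\]
again up to terms independent of $t_0$, which do not affect~\eqref{eq:genusone}. Here
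\begin{align*}
\Phi&\coloneqq-\frac{\hbar\partial_0}{2\sinh(\hbar\partial_0/2)}\sum_g\hbar^{2g-2}G_g,\\
T(t)&\coloneqq\sum_\lambda\exp\sum_{i\ge1}\Big(W\big(t+(\lambda_i-i+\tfrac12)\hbar\big)-W\big(t+(-i+\tfrac12)\hbar\big)\Big).
\end{align*}
Note that $\Phi(t+\frac\hbar2)-\Phi(t-\frac\hbar2)=W(t)$.

The subsets of $\ZZ+\frac12$ that differ from the negative half-line by a finite set are exactly the sets $\{\lambda_i-i+\frac12+n\}_{i\ge1}$, with $\lambda$ a partition and $n\in\ZZ$. Expanding the following product as a sum over these sets, we find
\begin{equation}
\prod_{k=\frac12,\frac32,\dots}\big(1-z^{-1}e^{W(t+k\hbar)}\big)\big(1-z\,e^{-W(t-k\hbar)}\big)=\sum_{n\in\ZZ}(-z)^{-n}e^{\Phi(t+n\hbar)-\Phi(t)}\,T(t+n\hbar).
\end{equation}
Set $z=e^{W(t-\hbar/2)}$. The two factors with index $k$ become $1-\tilde Q^{k\pm1/2}(1+O(\hbar))$, so both sides are well-defined series in $Q$ and $\hbar$. The second factor with $k=\frac12$ vanishes. Replacing $t$ by $t+\frac\hbar2$, we obtain~\eqref{eq:genusone}.
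\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:P2}]
Here $t_v=0$ for the three boundary points, $Q=-e^{-3t_0}$, $\int_V[t]^2=9t_0^2$ and $\chi(V)=3$. Bousseau's refined sheaves/Gromov--Witten correspondence~\cite{Bou}, together with the independence of the sheaf invariants of the Euler characteristic~\cite{MS}, states that
\[
\sum_{g\ge0}\sum_{d\ge1}\frac{(-1)^{d+g-1}}{3d}N^{\PP^2/E}_{g,d}\,\hbar^{2g-1}Q^d=\sum_{d,k\ge1}\frac1{k^2}\,\frac{\Omega_d(q^k)}{q^{k/2}-q^{-k/2}}\,Q^{kd}.
\]
Apply $3\hbar\,Q\partial_Q$ to both sides and substitute the result into Theorem~\ref{th:dP}.
\end{proof}

\end{document}
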